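\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{question}[introthm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ca}{\mathfrak{a}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}
\title[Almost Existence In Isolating Blocks]{Near-Symplectic Caps And Almost Existence In Isolating Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove a local almost existence theorem for Hamiltonian systems with two degrees of freedom. If an isolating block is taut and is not a product, then almost every nearby energy level has a closed orbit near the block. The same holds for connected sums of taut blocks and closed manifolds in which spheres have zero area. No contact type condition is imposed, and neither the energy levels nor the ambient manifold need be compact. The proof extends an arbitrary symplectic collar to a closed near-symplectic manifold.
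\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec:intro} An autonomous Hamiltonian has the \emph{almost existence property} if almost every compact regular energy level carries a closed orbit. Hofer-Zehnder \cite{HZ} and Struwe \cite{Str} established this property on $\R^{2n}$. Individual levels can be aperiodic, even in $\R^4$. Ginzburg-G\"urel \cite{GG} found a $C^2$ example, and a smooth one has appeared very recently \cite{Seifert}.

Fish-Hofer \cite{FH} derived almost existence from a supply of holomorphic curves in the ambient manifold. Prasad \cite{Pra} used curves of high degree to find two closed orbits on almost every compact regular level in $\R^4$. In dimension three, no ambient curves are needed for levels of contact type, by Taubes \cite{T07}, or for stable levels other than torus bundles, by Hutchings-Taubes \cite{HT}.

These results concern an entire compact level and do not locate the orbit. In scattering problems the levels are not compact, and in other problems one wants an orbit in a prescribed region. The natural local object is an isolating block \cite{CE}. A block that is not a product must trap some orbit. The \emph{local almost existence problem} asks whether it traps a closed orbit at almost every nearby energy. For general flows topology forces no closed orbit, because of Kuperberg's plug \cite{Kup}.

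The general results that we know of in this direction all have contact type hypotheses. Eliashberg-Hofer \cite{EH} showed that a contact $3$-manifold with standard spherical boundary and no closed Reeb orbit is a ball. Colin-Ghiggini-Honda \cite{CGH} proved that a sutured contact manifold with no closed Reeb orbit is a product, which is the closest predecessor of our theorem. Non-compact levels of mechanical Hamiltonians were treated by van den Berg-Pasquotto-Vandervorst \cite{BPV} and Suhr-Zehmisch \cite{SZ}.

In this paper, we solve the local problem for arbitrary Hamiltonians on arbitrary symplectic $4$-manifolds, under topological hypotheses on the block alone.

\subsection{Isolating Blocks} Let $H$ be a smooth function on a symplectic $4$-manifold $(M,\Omega)$.

\begin{introdef} A \emph{block} of energy $c$ is a compact, connected $3$-manifold with corners $N \subset H^{-1}(c)$ that contains no critical point of $H$ and whose boundary splits as
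\[\partial N = R_- \cup A \cup R_+.\]
Here the flow enters transversely along $R_-$ and exits transversely along $R_+$, and $A$ is a union of orbit segments from $\partial R_-$ to $\partial R_+$. We require $R_\pm$ to be non-empty and to have no closed components.
\end{introdef}

A block is a sutured manifold in the sense of Gabai \cite{Gab}. It is a \emph{product} if it is diffeomorphic to $R_- \times [0,1]$ with $A = \partial R_- \times [0,1]$. It is \emph{taut} if it is irreducible and the surfaces $R_\pm$ are incompressible and minimize the Thurston norm in $H_2(N,A)$. We also allow connected sums.

\begin{introdef} A block is \emph{semi-taut} if it is a connected sum $N_1 \# \cdots \# N_p \# Q$, where the $N_i$ are taut sutured manifolds and $Q$ is any closed $3$-manifold.
\end{introdef}

\subsection{Local Almost Existence} Our main result is the following.

\begin{introthm}[Local Almost Existence] \label{thm:main} Let $N$ be a semi-taut block of energy $c$ that is not a product, and suppose that $\Omega$ vanishes on $\pi_2(N)$. Then for any neighborhood $U \subset M$ of $N$, there is an $\epsilon > 0$ such that
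\[U \cap H^{-1}(t) \quad\text{contains a closed orbit for almost every}\quad t \in (c-\epsilon,c+\epsilon).\]
\end{introthm}

\noindent The condition on $\pi_2$ is automatic if $N$ is taut or if $\Omega$ is exact. There is no other condition on the cohomology class of $\Omega$.

\subsection{Near-Symplectic Caps} Since $M$ is arbitrary, it provides no holomorphic curves. We therefore discard $M$ and build a new ambient manifold. A closed $2$-form on an oriented $4$-manifold is \emph{near-symplectic} if it is self-dual for some metric and vanishes transversely as a section of $\Lambda^+$. Our second result holds with no convexity assumption at the boundary.

\begin{introthm}[Extension] \label{thm:extension} Let $\Omega$ be a symplectic form on $V = [a,b] \times Y$, where $Y$ is a closed, connected $3$-manifold. There is an integer $m$ with the following property. Let $V \subset X$ be an orientation preserving embedding into a closed, connected, oriented $4$-manifold such that
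\begin{itemize}
\item $X \setminus V$ has two components, each with $b^+ \ge m$, and
\item $[\Omega]$ is the restriction of a class in $H^2(X;\R)$.
\end{itemize}
Then $\Omega$ extends to a near-symplectic form on $X$.
\end{introthm}

\noindent Near-symplectic forms on closed manifolds with $b^+ > 0$ come from Hodge theory \cite{Hon}, and Gay-Kirby \cite{GK} built them from pieces with contact boundary. Our proof is closer to the Lax-Malgrange proof of Runge's theorem, which combines duality with unique continuation.

\vspace{3pt}

\emph{Proof Sketch For Theorem \ref{thm:main}.} We glue the exit of the block to its entrance. This gives a family $V$ of closed levels $Y$ with a transverse surface $R$, and we must find closed orbits that miss $R$. After passing to a finite cover, taut foliations embed $Y$ in a closed manifold $X$ with a non-zero Seiberg-Witten invariant. We extend $\Omega$ over $X$ by Theorem \ref{thm:extension}. A theorem of Taubes \cite{T99} then gives curves of fixed area for every almost complex structure on $V$. Because $N$ is not a product, we can force these curves to cross an interval of levels while having intersection number zero with $R$. Stretching along all levels at once turns their slices into the required orbits. \qed

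\begin{remark}[Attribution] Several steps adapt known ideas. Chen \cite{Che} used Taubes' curves in closed symplectic manifolds to find Reeb orbits, and the simultaneous stretching is due to Fish-Hofer \cite{FH}. The topological closure of a sutured manifold and the embedding by taut foliations follow Kronheimer-Mrowka \cite{KM04,KM10}. Detecting a non-product with two foliations goes back to Ghiggini \cite{Ghi} and Ni \cite{Ni}.
\end{remark}

\subsection{Examples} Consider a compact region in a regular level whose boundary is strictly convex for the flow. It becomes a block after one removes the short orbit segments near the tangencies. Theorem \ref{thm:main} therefore applies to many non-compact levels.

\begin{example}[Spherical Ends] Suppose that $\Omega$ is exact and that each component of $\partial N$ is a sphere with one entry disk and one exit disk. Then $N$ is semi-taut, and it is a product only if it is a ball. This gives a version of the Eliashberg-Hofer theorem without contact forms. For instance, let $H:\R^4 \to \R$ agree with
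\[p_1^2 - q_1^2 + p_2^2 + q_2^2\]
outside a compact set, and cut the levels off at $|q_1| = L$ for large $L$. We find that for almost every energy, each non-compact component of the level either is diffeomorphic to $\R^3$ or carries a closed orbit.
\end{example}

\begin{example}[Magnetic Scattering] Let $P$ and $B$ be compactly supported functions on $\R^2$, and take
\[H = \tfrac{1}{2}|p|^2 + P(q) \qquad\text{and}\qquad \Omega = dp \wedge dq + B(q)\, dq_1 \wedge dq_2.\]
Let $c > 0$ be a regular value for which the unbounded component of $\{P \le c\}$ has $k \ge 1$ boundary circles. The part of the level over this component with $|q| \le L$ gives a block. For $k = 1$, it is a product solid torus. An arc between two boundary circles lifts to a non-separating sphere, so in general the block is the connected sum of this solid torus with $k-1$ copies of $S^1 \times S^2$. Thus almost every energy with $k \ge 2$ has a closed orbit over the unbounded component, however strong the magnetic field is.
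\end{example}

\subsection{Towards General Blocks} Theorem \ref{thm:main} does not cover every block. The contact result of \cite{CGH} needs no tautness assumption, which suggests the following.

\begin{question} Does Theorem \ref{thm:main} hold for every block that is not a product? \end{question}

\noindent We do not answer this. If $R$ fails to minimize the Thurston norm, or if $Y$ contains a sphere of non-zero area, then the Seiberg-Witten invariants that we would use vanish.

\vspace{3pt}

\noindent {\bf Outline.} The proofs are arranged as follows.
\begin{itemize}
\item In {\bf Section \ref{sec:area}}, we define the crossing area and show that it bounds periods.
\item In {\bf Section \ref{sec:caps}}, we prove Theorem \ref{thm:extension}.
\item In {\bf Section \ref{sec:SW}}, we bound the crossing area using Seiberg-Witten invariants.
\item In {\bf Section \ref{sec:closures}}, we construct the closed manifolds and prove Theorem \ref{thm:main}.
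\end{itemize}

\section{Crossing Area} \label{sec:area} In this section, we reduce almost existence to the finiteness of a max-min of areas of holomorphic curves. Quantities of this type were introduced by McDuff-Siegel \cite{MSi} and Hutchings \cite{Hut}, and were defined for cobordisms by Chaidez-Tanny \cite{CT}.

\subsection{Collars And Curves} A \emph{collar} is a manifold $V = [a,b] \times Y$ with a symplectic form $\Omega$, where $Y$ is a closed, connected $3$-manifold. We write $t$ for the first coordinate, and we orient $Y$ so that $\Omega^2$ gives the product orientation. \emph{Orbits} are those of the vector-field $v$ defined by $\Omega(-,v) = dt$.

\begin{definition}[Transversal] A \emph{transversal} is a closed surface $R \subset Y$ such that $v$ is transverse to $\{t\} \times R$ in every level. We let $T_R(t) \in (0,\infty]$ be the least period of a closed orbit in $\{t\} \times Y$ that misses $R$.
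\end{definition}

The function $T_R$ is lower semi-continuous. We orient $R$ by $\Omega$, so that all orbits cross it positively. Since $R$ is symplectic with trivial normal bundle, we have
\begin{equation} \label{eqn:c1R} \langle c_1(TV),R\rangle = \chi(R).\end{equation}

Let $J$ be a compatible almost complex structure on $V$. A \emph{$J$-curve} is a proper $J$-holomorphic map $u:S \to \intr V$ of finite area $\int u^*\Omega$. The domain has no boundary and may be disconnected, and we record multiplicities by repeating components. At a regular value of $t \circ u$, the \emph{slice} $C_t$ is the $1$-cycle in $Y$ given by the level set, oriented as the boundary of the sublevel set. We say that $u$ is \emph{$R$-null} if $C_t \cdot R = 0$ for all regular $t$.

\begin{definition}[Crossing Area] Fix $a < a' < b' < b$. A $J$-curve is \emph{crossing} if the image of $t \circ u$ contains $(a,a')$ or $(b',b)$. The \emph{crossing area} is
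\[\ca(V,R;a',b') := \inf_{\mathcal{D}} \; \sup_{J \in \mathcal{D}} \; \inf_u \int u^*\Omega \in [0,\infty].\]
Here $\mathcal{D}$ ranges over $C^\infty$-dense sets of compatible almost complex structures, and $u$ ranges over crossing, $R$-null $J$-curves.
\end{definition}

\subsection{Periods} The next estimate uses the adiabatic stretching of Fish-Hofer \cite{FH}. We give a direct proof, since we have no genus bound and we must keep track of $R$.

\begin{prop}[Period Bound] \label{prop:period} For any collar and transversal,
\[\min\Big(\int_a^{a'} T_R \, dt, \; \int_{b'}^b T_R \, dt\Big) \le \ca(V,R;a',b').\]
\end{prop}

\begin{proof} Fix a finite number $E_0 > \ca(V,R;a',b')$.

\vspace{3pt}

{\bf Step 1.} We first express area in terms of slices. For a compatible $J$, we have $J\nabla t = v$. Set
\[\kappa = |dt|^{-2}, \qquad \lambda = -\kappa \cdot dt \circ J, \qquad \xi = \ker dt \cap \ker \lambda.\]
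Then $\lambda(v) = 1$, $|v|^2 = 1/\kappa$ and $v \perp \xi$. The form $\lambda$ is positive on a regular slice of a $J$-curve. We may therefore parametrize each loop $x(s)$ of the slice so that
\[\dot{x} = v + w \qquad\text{with}\qquad w \in \xi.\]
The vector $\nu = -\kappa J\dot{x}$ is tangent to the curve, with $dt(\nu) = 1$ and $\Omega(\nu,\dot{x}) = 1 + \kappa|w|^2$. The coarea formula gives
\begin{equation} \label{eqn:coarea} \int_a^b E(t)\, dt \le \int u^*\Omega \qquad\text{where}\qquad E(t) := \int_{C_t} (1 + \kappa|w|^2) \, ds.\end{equation}

{\bf Step 2.} Fix a compatible $J_1$ with gradient $\nabla_1 t$. Define $J_k$ to equal $J_1$ on $\xi$ and to send $\nabla_1 t$ to $kv$. This multiplies $\kappa$ by $k$, and it does not change $\lambda$ or the metric on $\xi$.

By the definition of $\ca$, there are $J_k'$ arbitrarily close to $J_k$ with crossing, $R$-null curves $u_k$ of area at most $E_0$. We choose them so close that their forms $\lambda$ are bounded in $C^1$, their metrics on $\xi$ are uniformly equivalent to a fixed metric, and $\kappa \ge c_0k$ for some $c_0 > 0$. After passing to a subsequence, every $t \circ u_k$ covers the same interval $I$, which is $(a,a')$ or $(b',b)$. By (\ref{eqn:coarea}) and Fatou's lemma,
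\[\int_I E_\infty \, dt \le E_0 \qquad\text{where}\qquad E_\infty := \liminf_k E_k.\]
By Sard's theorem, almost every $t \in I$ is regular for every $u_k$. It suffices to prove that $T_R(t) \le E_\infty(t)$ for such $t$. We may assume that $E_\infty(t)$ is finite, and we pass to a subsequence with $E_k(t) \to E_\infty(t)$.

\vspace{3pt}

{\bf Step 3.} We claim that the loops in these slices are not short. Let $x:\R/\ell\Z \to Y$ be one of them and put $\beta = \int |w| \, ds$. With $C$ denoting constants independent of $k$, we have
\[\ell \le C, \qquad \int |w|^2 \, ds \le C/k, \qquad \beta^2 \le C\ell/k.\]
The loop stays within distance $C(\ell + \beta)$ of $x(0)$. So there is an $\ell_0 > 0$ such that, if $\ell < \ell_0$ and $k$ is large, the loop lies in one of finitely many charts in which $v$ is constant. Let $h$ be the linear function in this chart with $dh = \lambda$ at $x(0)$. Then $dh(v) = 1$ everywhere, and
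\[|dh(w)| = |(dh - \lambda)(w)| \le C(\ell + \beta)|w|.\]
Since $dh$ integrates to zero around the loop, we get
\[\ell \le C(\ell + \beta)\beta \le C\ell \cdot (\beta + 1/k).\]
This is impossible for large $k$. Thus $\ell \ge \ell_0$.

\vspace{3pt}

{\bf Step 4.} The slices are non-empty, and by Step 3 they have a bounded number of loops. These loops are bounded in $W^{1,2}$, and $w \to 0$ in $L^2$. Along a subsequence, they therefore converge uniformly to closed orbits $\gamma_1,\dots,\gamma_n$, with $n \ge 1$ and total period at most $E_\infty(t)$. The curves are $R$-null, so $\sum_i \gamma_i \cdot R = 0$. All crossings are positive, so every $\gamma_i$ misses $R$.
\end{proof}

\begin{cor}[Almost Existence Criterion] \label{cor:criterion} Suppose that some finite cover $(\widetilde{V},\widetilde{R})$ of $(V,R)$ has finite crossing area for all $a' < b'$. Then $T_R$ is finite almost everywhere.
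\end{cor}

\begin{proof} Closed orbits that miss $\widetilde{R}$ project to closed orbits that miss $R$, so we may assume that the cover is trivial. If $\{T_R = \infty\}$ has positive measure, choose $a' < b'$ so that it has positive measure in both $(a,a')$ and $(b',b)$. This contradicts Proposition \ref{prop:period}.
\end{proof}

\section{Near-Symplectic Caps} \label{sec:caps} In this section, we prove Theorem \ref{thm:extension}. We use two standard facts repeatedly.
\begin{itemize}
\item A closed and coclosed form on a connected manifold that vanishes on an open set vanishes identically \cite{Aro}.
\item Where $\Omega^2 > 0$, the metrics making $\Omega$ self-dual form a bundle with contractible fibers. So if $\Omega$ is self-dual near its zero set and $\Omega^2 > 0$ off that set, then $\Omega$ is self-dual for a global metric.
\end{itemize}

\subsection{Self-Dual Forms On Cylinders} Fix a metric on a closed, oriented $3$-manifold $Y$. A self-dual form on $\R_s \times Y$ can be written as $ds \wedge \theta + *\theta$ for a path $\theta(s)$ of $1$-forms. It is closed if and only if
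\[d{*\theta} = 0 \qquad\text{and}\qquad \partial_s\theta = *d\theta.\]
The operator $*d$ on coclosed $1$-forms is self-adjoint with discrete spectrum. Thus every closed self-dual form on a cylinder is a sum of \emph{modes}
\begin{equation} \label{eqn:mode} e^{\mu s}(ds \wedge \theta + *\theta) \qquad\text{with}\qquad *d\theta = \mu\theta.\end{equation}
If $\mu \neq 0$, this mode is the differential of $\mu^{-1}e^{\mu s}\theta$.

\subsection{Construction Of Caps} We will approximate the boundary values of $\Omega$ by finitely many modes and extend each of them with an error supported in a ball. The errors are then dominated by a harmonic form that is negligible at the boundary.

\begin{prop}[Caps] \label{prop:caps} Let $([0,1] \times Y,\Omega)$ be a collar. There is an integer $m$ with the following property. Let $W$ be a compact, connected, oriented $4$-manifold that contains $[0,1] \times Y$ as an oriented neighborhood of $\partial W = \{0\} \times Y$. Suppose that $b^+(W) \ge m$ and that $[\Omega]$ extends to $H^2(W;\R)$. Then there is a closed $2$-form on $W$ that equals $\Omega$ near $\partial W$ and is self-dual for some metric.
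\end{prop}

\begin{proof} Let $\omega$ be the restriction of $\Omega$ to $\{1\} \times Y$. It is nowhere zero.

\vspace{3pt}

{\bf Step 1.} We choose $m$. There is an $\epsilon > 0$ such that any closed $\omega'$ with
\begin{equation} \label{eqn:tolerance} [\omega'] = [\omega] \qquad\text{and}\qquad \|\omega' - \omega\|_{C^2} < \epsilon\end{equation}
is the restriction to $\{1\} \times Y$ of a symplectic form on $[0,1] \times Y$ that equals $\Omega$ near $\{0\} \times Y$. Indeed, $\omega' - \omega = d\alpha$ with $\alpha$ small in $C^1$, and we take $\Omega + d(f(t)\alpha)$ for a cutoff function $f$.

Fix a metric on $Y$ and expand the coclosed form $*\omega$ in eigenforms of $*d$. We obtain eigenforms $\theta_0,\dots,\theta_n$ with eigenvalues $\mu_j$ such that
\[\Big\|\omega - \sum_j *\theta_j\Big\|_{C^2} < \epsilon/2.\]
Here $\theta_0$ is the harmonic part of $*\omega$, and $\mu_j \neq 0$ for $j \ge 1$. Choose $\Lambda > 0$ with $|\mu_j| \le \Lambda$ for all $j$. Let $m - 1$ be the number of eigenvalues in $(0,\Lambda]$, counted with multiplicity.

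\vspace{3pt}

{\bf Step 2.} We find a rapidly decaying form. Let $\widehat{W} = ((-\infty,0] \times Y) \cup W$, with a metric that is cylindrical on the end. By \cite[Prop.~4.9]{APS}, the closed self-dual $L^2$ forms on $\widehat{W}$ make up a space of dimension $b^+(W) \ge m$. On the end, they contain only modes with $\mu > 0$. Hence there is a non-zero such form $\eta$ that contains only modes with $\mu > \Lambda$. By unique continuation, $\eta$ is nowhere zero on some closed ball $B \subset \intr W$.

\vspace{3pt}

{\bf Step 3.} We extend the modes. Let $L^2_\delta$ consist of the forms $\beta$ with $e^{-\delta s}\beta \in L^2$, where $s$ is extended smoothly over $W$, and define $W^{1,2}_\delta$ similarly. For $\delta$ outside a discrete set, the elliptic operator
\[d^* \oplus d^-:W^{1,2}_\delta(\Lambda^1) \to L^2_\delta(\Lambda^0 \oplus \Lambda^-)\]
is Fredholm \cite{LM}. Fix such a $\delta > \Lambda$, with no eigenvalue of $*d$ in $(\Lambda,\delta]$. The image of $d^-$ is then closed and of finite codimension. We claim that
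\begin{equation} \label{eqn:onto} L^2_\delta(\Lambda^-) = \operatorname{im}(d^-) + C^\infty_c(\intr B;\Lambda^-).\end{equation}
The right side is closed. An anti-self-dual form in its annihilator is coclosed, hence also closed, and it vanishes on $B$. It is zero by unique continuation, which proves the claim.

For each $j$, choose a closed form on $\widehat{W}$ that equals the mode (\ref{eqn:mode}) of $\theta_j$ for $s \le -1$. This is possible for $j \ge 1$ because the mode is exact, and for $j = 0$ because $[*\theta_0] = [\omega]$ extends over $W$. The anti-self-dual part of this form has compact support. By (\ref{eqn:onto}), we can add some $d\alpha_j$ with $\alpha_j \in W^{1,2}_\delta$ to get a closed form $\zeta_j$ whose anti-self-dual part is smooth and supported in $\intr B$. The form $\zeta_j$ is smooth by elliptic regularity. For $s \le -1$, the correction $d\alpha_j$ is closed, self-dual and in $L^2_\delta$, so it contains only modes with $\mu > \delta$.

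\vspace{3pt}

{\bf Step 4.} For constants $K,L \ge 2$, consider the closed form
\[\Omega_L := \sum_j e^{\mu_j L}\zeta_j + Ke^{\Lambda L}\eta.\]
It is self-dual outside $B$. On $B$, the difference $e^{-\Lambda L}\Omega_L - K\eta$ is bounded independently of $K$ and $L$. We can therefore fix $K$ so that $\Omega_L^2 > 0$ on $B$ for every $L$. The restriction of $\Omega_L$ to $\{-L\} \times Y$ is
\[\omega' = \sum_j *\theta_j + O\big(e^{(\Lambda - \delta)L}\big),\]
where the error is exact and the estimate holds in $C^2$. So $\omega'$ satisfies (\ref{eqn:tolerance}) for large $L$. In particular, $\Omega_L$ is symplectic near $\{-L\} \times Y$.

Step 1 gives a symplectic form on $[0,1] \times Y$ with the same restriction $\omega'$ to $\{1\} \times Y$. Both forms induce the product orientation. By the neighborhood theorem for hypersurfaces, we may glue this collar to $(\widehat{W} \setminus \{s < -L\},\Omega_L)$. The result is diffeomorphic to $W$ by a map that is the identity near $\partial W$. The glued form is self-dual near its zeros and has positive square elsewhere, so it is self-dual for some metric.
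\end{proof}

\subsection{Transversality} It remains to make the zeros transverse. We use exact perturbations, so that they can be cut off near the collar.

\begin{lemma}[Transversality] \label{lem:transverse} Let $\Omega$ be a closed self-dual form on a closed, connected Riemannian $4$-manifold $X$. Suppose that $\Omega$ is nowhere zero on a compact set $V$ with non-empty interior. Then some near-symplectic form agrees with $\Omega$ on $V$.
\end{lemma}

\begin{proof} Fix an open ball $B \subset V$, and let $\mathcal{A}$ be the space of smooth $1$-forms $\alpha$ with $d^-\alpha$ supported in $B$. We claim that for $x \notin V$, the map
\[\mathcal{A} \to \Lambda^+_x \qquad\text{given by}\qquad \alpha \mapsto d\alpha(x)\]
is onto. Suppose that $\sigma \in \Lambda^+_x$ is orthogonal to its image. Let $G$ be the Green operator and $\mathcal{H}^-$ the space of harmonic anti-self-dual forms. If $\beta \perp \mathcal{H}^-$ is anti-self-dual, then $\alpha = 2d^*G\beta$ solves $d^-\alpha = \beta$. So the distribution
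\[\beta \mapsto \langle 2dd^*G\beta(x),\sigma\rangle\]
vanishes on those $\beta \perp \mathcal{H}^-$ that are supported in $B$. It therefore agrees on $B$ with an element of $\mathcal{H}^-$. Subtracting this element gives an anti-self-dual distribution $\rho$ that vanishes on $B$.

An exact self-dual form is zero, so $d\alpha = 2dd^*G(d^-\alpha)$ for every $\alpha$. Hence $\langle \rho,d\alpha\rangle = \langle d\alpha(x),\sigma\rangle$, which means that $\rho - \sigma\delta_x$ is coclosed. By unique continuation, $\rho$ is supported at $x$. Its Fourier transform in a chart is a polynomial. If this has positive degree, its leading term $\rho_{\text{top}}$ satisfies $\iota_\xi\rho_{\text{top}}(\xi) = 0$ for all $\xi$. This is impossible, since a non-zero anti-self-dual form is non-degenerate. So $\rho = \rho_0\delta_x$ and $\iota_\xi(\rho_0 - \sigma) = 0$ for all $\xi$. Then $\sigma = \rho_0$ is both self-dual and anti-self-dual, and the claim follows.

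Choose a finite-dimensional subspace of $\mathcal{A}$ that surjects onto $\Lambda^+_x$ for all $x$ near $\Omega^{-1}(0)$. Let $f$ be a function that is $1$ near $\Omega^{-1}(0)$ and $0$ near $V$. By Sard's theorem, for a generic small $\alpha$ in this subspace, $\Omega + d(f\alpha)$ is self-dual with transverse zeros near $\Omega^{-1}(0)$. It has positive square elsewhere, so it is near-symplectic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}] Extend $\Omega$ to a slightly larger collar. Apply Proposition \ref{prop:caps} to each of its two ends, and let $m$ be the larger of the two integers. This extends $\Omega$ to a closed form on $X$ that is self-dual for some metric. Now apply Lemma \ref{lem:transverse}.
\end{proof}

\section{Curves From Seiberg-Witten Theory} \label{sec:SW} In this section, we give a topological criterion for the crossing area to be finite.

\subsection{Taubes' Theorem} Let $X$ be a closed, connected, oriented $4$-manifold with $b^+ \ge 2$, and let $\s$ be a spin$^c$ structure. Holonomy around a loop $\gamma$ defines a degree one class $\mu(\gamma)$ on the Seiberg-Witten moduli space. When this space has dimension $k$, we write $\SW(\s;\gamma_1,\dots,\gamma_k)$ for the integral of $\mu(\gamma_1) \cdots \mu(\gamma_k)$. For $k = 0$, this is the usual invariant $\SW(\s)$.

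\begin{thm}[Taubes] \label{thm:taubes} Let $\Omega$ be a near-symplectic form on $X$ with zero set $Z$, and let $J$ be the almost complex structure on $X \setminus Z$ given by its metric. Suppose that $\SW(\s;\gamma_1,\dots,\gamma_k) \neq 0$. Then there is a closed $J$-holomorphic subvariety $C \subset X \setminus Z$ with $\int_C \Omega < \infty$, whose irreducible components $C_i$ carry positive integer weights $m_i$ such that
\begin{equation} \label{eqn:class} 2\sum_i m_i[C_i] \quad\text{is Poincar\'e dual to}\quad c_1(\s) - c_1(J) \in H^2(X \setminus Z).\end{equation}
If $k \ge 1$ and $\gamma_1$ misses $Z$, then $C$ can be chosen to meet $\gamma_1$.
\end{thm}

\begin{proof} This follows from \cite[Thm.~2.2]{T99}. That theorem starts from any sequence of solutions $(A_n,\psi_n)$ of the equations perturbed by $r_n\Omega$ with $r_n \to \infty$. It produces $C$ satisfying (\ref{eqn:class}) as a Hausdorff limit of the zero sets of $\alpha_n$, where $\alpha_n$ is the component of $\psi_n$ in the $(-i)$-eigenline of suitably normalized Clifford multiplication by $\Omega$.

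For the last claim, it suffices to find for each $r$ a solution whose component $\alpha$ vanishes somewhere on $\gamma_1$. Suppose that there is none. By compactness, there is still none after a small generic perturbation of the equations. On the perturbed moduli space, $\alpha$ trivializes its line bundle along $\gamma_1$, and this lifts the holonomy to a real valued function. So $\mu(\gamma_1) = 0$ and the invariant vanishes, which is a contradiction.
\end{proof}

\begin{lemma}[Area] \label{lem:area} In Theorem \ref{thm:taubes}, there are finitely many components, and the area $\sum_i m_i\int_{C_i}\Omega$ depends only on $\Omega$ and $\s$.
\end{lemma}

\begin{proof} Let $\rho$ be the distance to $Z$, so that $|\Omega|$ is comparable to $\rho$ near $Z$. The radial homotopy gives a primitive of $\Omega$ near $Z$ of size $O(\rho^2)$. Cut it off to a $1$-form $\beta$ on $X$. Then $\Omega' = \Omega - d\beta$ has compact support in $X \setminus Z$.

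Let $f_\epsilon$ be a cutoff function that is $0$ for $\rho \le \epsilon$ and $1$ for $\rho \ge 2\epsilon$. Then $|df_\epsilon \wedge \beta|$ is bounded by a constant times $|\Omega|$. By Stokes' theorem,
\[\Big|\int_{C_i} f_\epsilon \, d\beta\Big| = \Big|\int_{C_i} df_\epsilon \wedge \beta\Big| \le \text{const} \cdot \int_{C_i \cap \{\rho \le 2\epsilon\}} \Omega \longrightarrow 0.\]
Thus $\int_{C_i}\Omega = \int_{C_i}\Omega'$. In particular, each $C_i$ meets the support of $\Omega'$, so there are finitely many. By (\ref{eqn:class}), the area is half the pairing of $c_1(\s) - c_1(J)$ with $\Omega'$. The class $c_1(J)$ is the same for all compatible $J$.
\end{proof}

\subsection{Models} We now isolate the topological data that forces curves to cross a collar.

\begin{definition}[Model] \label{def:model} Let $(V,\Omega)$ be a collar with transversal $R$, and let $m \ge 1$. An \emph{$m$-model} is an embedding $V \subset X$ satisfying the hypotheses of Theorem \ref{thm:extension} for this $m$, together with a spin$^c$ structure $\s$ on $X$ such that
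\[\langle c_1(\s),R\rangle = \chi(R)\]
and one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item (Homology) $\SW(\s) \neq 0$, and $c_1(\s)|_V \neq c_1(TV)$ in $H^2(V;\R)$.
\item (Loop) $\Omega$ vanishes on $\pi_2(V)$, and $\SW(\s;\gamma_1,\dots,\gamma_k) \neq 0$ for some $k \ge 1$ loops with $\gamma_1 \subset V$.
\end{enumerate}
\end{definition}

\begin{prop}[Finiteness] \label{prop:finite} If $(V,R)$ has an $m$-model for every $m$, then $\ca(V,R;a',b')$ is finite for all $a' < b'$.
\end{prop}

\begin{proof} Take $m$ from Theorem \ref{thm:extension}, fix an $m$-model, and extend $\Omega$ to a near-symplectic form on $X$. Every compatible $J$ on $V$ is induced by a metric on $X$ for which this form is self-dual. Restricting the subvariety of Theorem \ref{thm:taubes} to $\intr V$ gives a $J$-curve $u$. By Lemma \ref{lem:area}, its area is bounded independently of $J$. By (\ref{eqn:class}), its slices satisfy
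\[2[C_t] = \pm \operatorname{PD}\big((c_1(\s) - c_1(TV))|_Y\big).\]
So $u$ is $R$-null by (\ref{eqn:c1R}). In case (a), every regular slice is non-zero in homology. Since $u$ is proper, it meets every level.

In case (b), we take $J$ in the dense set for which all simple closed curves in $\intr V$ are regular \cite{MSa,Wen}. Such a curve is not a sphere, since spheres have zero area. Its self-intersection number is zero, since it lies in $[a,b] \times Y$. If it has genus $g$, the adjunction inequality gives $c_1 \le 2 - 2g$, so its index satisfies
\[2(c_1 + g - 1) \le 2 - 2g \le 0.\]
There are therefore only countably many such curves. Choose a level in $(a',b')$ transverse to all of them, and homotope $\gamma_1$ to a loop in this level that misses them. By Theorem \ref{thm:taubes}, we may assume that $u$ meets $\gamma_1$. A component of the domain that meets $\gamma_1$ cannot be compact. Since $u$ is proper, its image under $t \circ u$ contains $(a,a')$ or $(b',b)$.
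\end{proof}

\section{Closures Of Blocks} \label{sec:closures} In this section, we turn a block into a collar and construct models for a finite cover of it.

\subsection{Topological Background} All foliations are oriented and co-oriented, and $x$ denotes the Thurston norm. We use the following results, in which $Y$ is closed, oriented and irreducible.

\begin{enumerate}[label=(T\arabic*)]
\item \label{T:gabai} (Gabai \cite{Gab}) Gluing taut sutured manifolds along essential product annuli gives a taut sutured manifold. A taut sutured manifold $N$ with $H_2(N,\partial N) \neq 0$ has a taut foliation with $R_\pm$ as leaves. Every non-zero class in $H_2(Y;\Z)$ is represented by a union of compact leaves of a taut foliation.
\item \label{T:thurston} (Thurston \cite{Thu}) Compact leaves of a taut foliation minimize $x$, and its Euler class lies in the dual unit ball, which is a polytope. The fibered classes are those in the open cones over certain top-dimensional faces of the unit ball. An incompressible surface homologous to a fiber is isotopic to that fiber.
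\item \label{T:agol} (Agol, Wise, Przytycki-Wise \cite{A08,A13,PW}, see \cite{AFW}) If $\pi_1(Y)$ is infinite, then some finite cover has $b_1 > 0$. If $Y$ is not a graph manifold, then every class in $H^1(Y;\Z)$ pulls back to a limit of fibered classes in some finite cover.
\end{enumerate}

Each vertex $e$ of the dual ball is the real Euler class of a taut foliation, provided that $x \neq 0$. To see this, apply \ref{T:gabai} to an integral class in the open cone on which $x = -e$, and use \ref{T:thurston}. The next lemma is a variant of a construction in \cite{KM04}.

\begin{lemma}[Embedding] \label{lem:embedding} Let $Y_1,\dots,Y_n$ be closed, connected, oriented, irreducible $3$-manifolds with taut foliations $\mathcal{F}_i$, and let $m \ge 1$. Then the products $[-1,1] \times Y_i$ embed disjointly, preserving orientation, in a closed, connected symplectic $4$-manifold $X_0$ such that
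\begin{itemize}
\item the complement has one component bounded by each $\{-1\} \times Y_i$ and one component bounded by all of the $\{1\} \times Y_i$, and each of these has $b^+ \ge m$,
\item the map $H^2(X_0;\R) \to \bigoplus_i H^2(Y_i;\R)$ is onto, and
\item $c_1(TX_0)$ restricts to $e(\mathcal{F}_i)$ on $Y_i$.
\end{itemize}
\end{lemma}

\begin{proof} By Eliashberg-Thurston \cite{ET}, extended to Gabai's foliations by Bowden \cite{Bow} and Kazez-Roberts \cite{KR}, each $[-1,1] \times Y_i$ has a symplectic form that is positive on $\mathcal{F}_i$ and has weakly convex contact boundary. Its first Chern class is $e(\mathcal{F}_i)$. These conditions are open. After adding small closed forms, we may assume that the total class in $\bigoplus_i H^2(Y_i;\R)$ lies in no proper rational subspace.

Join the boundaries $\{1\} \times Y_i$ by Weinstein $1$-handles. On each boundary component, attach Weinstein $2$-handles along $m$ Legendrian knots in disjoint Darboux balls, each with Thurston-Bennequin number at least $2$. These give $m$ disjoint surfaces of positive square. Finally, cap each boundary component using Eliashberg \cite{Eli} or Etnyre \cite{Etn}. The image of $H^2(X_0;\R)$ is a rational subspace that contains the symplectic class, so it is everything.
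\end{proof}

By Taubes \cite{T94}, the canonical spin$^c$ structure $\s_0$ of $X_0$ has $c_1(\s_0) = c_1(TX_0)$ and $\SW(\s_0) = \pm 1$.

\subsection{Symplectic Closures} For the rest of the paper, $N = N_1 \# \cdots \# N_p \# Q$ and $U$ are as in Theorem \ref{thm:main}, and $c = 0$.

\begin{lemma}[Closure] \label{lem:closure} For small $\epsilon$, there is a collar $V = [-\epsilon,\epsilon] \times Y$ with a transversal $R$ that has the following properties.
\begin{enumerate}[label=(\alph*)]
\item (Orbits) If $T_R(t) < \infty$, then $U \cap H^{-1}(t)$ contains a closed orbit.
\item (Topology) We have $Y = Y_1 \# \cdots \# Y_p \# Q$ and $R = R_1 \cup \dots \cup R_p$. Each $Y_i$ is irreducible and has a taut foliation with $R_i$ as a leaf of genus at least $2$. The form $\Omega$ vanishes on $\pi_2(Y)$.
\item (Taut Case) If $N$ is taut, then $Y$ is not a graph manifold and $[R]$ is not a fibered class.
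\end{enumerate}
\end{lemma}

\begin{proof} Extend $R_-$ to a hypersurface $S_- \subset M$ transverse to the flow. The characteristic line of $S_-$ is then transverse to the levels of $H$. Following this line and then the flow gives coordinates $(z,t,\tau)$ near $S_-$ in which
\begin{equation} \label{eqn:box} H = t \qquad\text{and}\qquad \Omega = \sigma + dt \wedge d\tau.\end{equation}
Here $z \in R_-$ and $\sigma = \Omega|_{R_-}$. The coordinates extend along the orbits near $A$, where $R_+$ is a graph $\tau = T(z)$. Extend $R_+$ to a transverse hypersurface $S_+$ that is given near $A$ by the same equation. For small $\epsilon$, the hypersurfaces $S_\pm$ and $\{z \in \partial R_-\}$ cut out a region of $H^{-1}[-\epsilon,\epsilon]$ that lies in $U$ and is diffeomorphic to $[-\epsilon,\epsilon] \times N$.

For each $i$, glue a connected surface $F_i$ of genus $2$ to the whole boundary of $R_-(N_i)$. Extend $\sigma$ and $T > 0$ over $F_i$, and attach the piece
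\[\{(z,t,\tau) \; : \; z \in F_i, \; |t| \le \epsilon, \; 0 \le \tau \le T(z)\}\]
with the structure (\ref{eqn:box}). In the zero level, this replaces $N_i$ by $\overline{N}_i = N_i \cup (F_i \times [0,1])$, which has closed, connected entry and exit surfaces $R_i^\pm$. These have the same genus, since $N_i$ is taut. They have the same area by Stokes' theorem, since the connected sum spheres have zero area.

By Moser's theorem, any orientation preserving diffeomorphism $h_i:R_i^+ \to R_i^-$ is isotopic to an area preserving one. The enlarged hypersurfaces $S_\pm$ have neighborhoods of the form (\ref{eqn:box}), so we can glue them using these maps. We obtain a collar $V$ in which the images $R_i$ of $R_i^\pm$ form a transversal. Every orbit that enters an attached piece crosses $R$, which proves (a).

If $N_i$ is a ball, then $\overline{N}_i$ is a product. Otherwise $R_\pm(N_i)$ has no disk components, and $\overline{N}_i$ is taut by \ref{T:gabai}. In both cases $Y_i$ is irreducible, $R_i$ is incompressible, and \ref{T:gabai} provides the foliation. The $\pi_1$-module $\pi_2(Y)$ is then generated by spheres in $N$. This proves (b).

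For (c), we have $p = 1$ and $Q = S^3$. Choose $h_1$ to preserve a once-punctured torus in $F_1$ and to act on it by an Anosov class. Then $Y$ contains a hyperbolic punctured torus bundle. Its boundary is incompressible in $Y$, because $R$ is incompressible and any other slope has non-zero intersection number with $R$. So $Y$ is not a graph manifold. If $[R]$ were fibered, then $\overline{N}_1$ would be a product by \ref{T:thurston}. The annuli $A$ are incompressible and join its two boundary components, so they would be isotopic to vertical annuli. Then $N$ would be a product, contrary to hypothesis.
\end{proof}

\subsection{Construction Of Models} We treat the irreducible and reducible cases separately.

\begin{prop}[Taut Blocks] \label{prop:taut} If $N$ is taut, then some finite cover of $(V,R)$ has an $m$-model for every $m$.
\end{prop}

\begin{proof} By Lemma \ref{lem:closure}(c) and \ref{T:agol}, there is a finite cover $\widetilde{Y}$ in which $[\widetilde{R}]$ is a limit of fibered classes. This class is not itself fibered, since a class is fibered if its pullback to a finite cover is \cite{AFW}. By \ref{T:thurston}, it therefore lies in no open cone over a top-dimensional face. The surface $\widetilde{R}$ is a union of leaves of a taut foliation, so $x(\widetilde{R}) = -\chi(\widetilde{R}) > 0$. It follows that at least two vertices $e$ of the dual ball satisfy
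\[\langle e,\widetilde{R}\rangle = \chi(\widetilde{R}).\]
Choose one that differs from $c_1(T\widetilde{V})$, and realize it by a taut foliation. Lemma \ref{lem:embedding} with $n = 1$ gives a manifold $X_0$, and we identify $\widetilde{V}$ smoothly with $[-1,1] \times \widetilde{Y} \subset X_0$. Then $(X_0,\s_0)$ is an $m$-model of type (a).
\end{proof}

\begin{prop}[Reducible Blocks] \label{prop:reducible} If $p \ge 2$ or $Q \neq S^3$, then some finite cover of $(V,R)$ has an $m$-model for every $m$.
\end{prop}

\begin{proof} {\bf Step 1.} We choose the cover. The manifold $Y$ has at least two prime summands, and their fundamental groups $G_i$ are non-trivial by the Poincar\'e conjecture. Choose proper normal subgroups $G_i' \subset G_i$ of finite index. Take $G_i'$ to be trivial if $G_i$ is finite, and to have $b_1 > 0$ otherwise, using \ref{T:agol}. Let $\widetilde{Y}$ be the cover given by the kernel of $\pi_1(Y) \to \prod_i G_i/G_i'$.

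This cover is assembled from covers of the summands, each with at least two balls removed. The graph that records the gluing has no leaves, so it contains a cycle. Hence
\[\widetilde{Y} = Y_1' \# \cdots \# Y_n' \# \, k(S^1 \times S^2) \qquad\text{with}\qquad n,k \ge 1,\]
where each $Y_j'$ is irreducible with $b_1 > 0$. The surface $\widetilde{R}$ is a union of surfaces $R_j' \subset Y_j'$. If $R_j'$ is non-empty, let $\mathcal{F}_j$ be the lift of the foliation in Lemma \ref{lem:closure}(b), oriented to agree with $R_j'$. Otherwise, let $\mathcal{F}_j$ be any taut foliation. In both cases,
\begin{equation} \label{eqn:euler} \langle e(\mathcal{F}_j),R_j'\rangle = \chi(R_j').\end{equation}

{\bf Step 2.} We construct the model. Apply Lemma \ref{lem:embedding} to the $Y_j'$, and form
\[X = X_0 \# \, k(S^1 \times S^3),\]
taking the connected sums in the region on the positive side of all the $Y_j'$. In each new summand, choose a standard $S^1 \times B^3$ away from the connected sum ball. Join these $k$ regions and the $n$ regions on the negative sides of the $Y_j'$ along a tree of thickened arcs. The result is a boundary connected sum, and its oriented boundary is $\widetilde{Y}$. We identify $\widetilde{V}$ with a neighborhood of this boundary.

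Both sides are connected and have $b^+ \ge m$. The class $[\Omega]$ vanishes on spheres, so it has no component in the $S^1 \times S^2$ summands. It therefore extends over $X$ by Lemma \ref{lem:embedding}. Let $\s$ be the extension of $\s_0$ to $X$. By (\ref{eqn:euler}), we have $\langle c_1(\s),\widetilde{R}\rangle = \chi(\widetilde{R})$.

Finally, let $\gamma_i \subset \widetilde{Y}$ be the circle factor of the $i$-th $S^1 \times S^2$. It generates the first homology of the $i$-th $S^1 \times S^3$. The connected sum formula for $S^1 \times S^3$ \cite[\S 2]{OS} gives
\[\SW_X(\s;\gamma_1,\dots,\gamma_k) = \pm\SW_{X_0}(\s_0) = \pm 1.\]
So $(X,\s)$ is an $m$-model of type (b).
\end{proof}

\subsection{Proof Of Theorem \ref{thm:main}} Let $(V,R)$ be the closure from Lemma \ref{lem:closure}. By Propositions \ref{prop:taut} and \ref{prop:reducible}, some finite cover has an $m$-model for every $m$. Its crossing areas are finite by Proposition \ref{prop:finite}. By Corollary \ref{cor:criterion}, $T_R(t)$ is finite for almost every $t \in (-\epsilon,\epsilon)$. For each such $t$, Lemma \ref{lem:closure}(a) gives a closed orbit in $U \cap H^{-1}(t)$. \qed

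\begin{thebibliography}{CGH24}

\bibitem[Ago08]{A08} I.~Agol. Criteria for virtual fibering. \emph{J. Topol.} 1, 2008.

\bibitem[Ago13]{A13} I.~Agol. The virtual Haken conjecture. \emph{Doc. Math.} 18, 2013.

\bibitem[Aro57]{Aro} N.~Aronszajn. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \emph{J. Math. Pures Appl.} 36, 1957.

\bibitem[AFW15]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton. \emph{3-manifold groups}. European Mathematical Society, 2015.

\bibitem[APS75]{APS} M.~Atiyah, V.~Patodi and I.~Singer. Spectral asymmetry and Riemannian geometry I. \emph{Math. Proc. Cambridge Philos. Soc.} 77, 1975.

\bibitem[BPV09]{BPV} J.~B.~van den Berg, F.~Pasquotto and R.~Vandervorst. Closed characteristics on non-compact hypersurfaces in $\R^{2n}$. \emph{Math. Ann.} 343, 2009.

\bibitem[Bow16]{Bow} J.~Bowden. Approximating $C^0$-foliations by contact structures. \emph{Geom. Funct. Anal.} 26, 2016.

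\bibitem[CT23]{CT} J.~Chaidez and S.~Tanny. Elementary SFT spectral gaps and the strong closing property. arXiv:2312.17211.

\bibitem[Che00]{Che} W.~Chen. Pseudo-holomorphic curves and the Weinstein conjecture. \emph{Comm. Anal. Geom.} 8, 2000.

\bibitem[CGH24]{CGH} V.~Colin, P.~Ghiggini and K.~Honda. Sutured Heegaard Floer and embedded contact homologies are isomorphic. Preprint, 2024.

\bibitem[CE71]{CE} C.~Conley and R.~Easton. Isolated invariant sets and isolating blocks. \emph{Trans. Amer. Math. Soc.} 158, 1971.

\bibitem[Eli04]{Eli} Y.~Eliashberg. A few remarks about symplectic filling. \emph{Geom. Topol.} 8, 2004.

\bibitem[EH94]{EH} Y.~Eliashberg and H.~Hofer. A Hamiltonian characterization of the three-ball. \emph{Differential Integral Equations} 7, 1994.

\bibitem[ET98]{ET} Y.~Eliashberg and W.~Thurston. \emph{Confoliations}. American Mathematical Society, 1998.

\bibitem[Etn04]{Etn} J.~Etnyre. On symplectic fillings. \emph{Algebr. Geom. Topol.} 4, 2004.

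\bibitem[FH22]{FH} J.~Fish and H.~Hofer. Almost existence from the feral perspective and some questions. \emph{Ergodic Theory Dynam. Systems} 42, 2022.

\bibitem[Gab83]{Gab} D.~Gabai. Foliations and the topology of 3-manifolds. \emph{J. Differential Geom.} 18, 1983.

\bibitem[GK04]{GK} D.~Gay and R.~Kirby. Constructing symplectic forms on 4-manifolds which vanish on circles. \emph{Geom. Topol.} 8, 2004.

\bibitem[Ghi08]{Ghi} P.~Ghiggini. Knot Floer homology detects genus-one fibred knots. \emph{Amer. J. Math.} 130, 2008.

\bibitem[GG03]{GG} V.~Ginzburg and B.~G\"urel. A $C^2$-smooth counterexample to the Hamiltonian Seifert conjecture in $\R^4$. \emph{Ann. of Math.} 158, 2003.

\bibitem[HZ87]{HZ} H.~Hofer and E.~Zehnder. Periodic solutions on hypersurfaces and a result by C.~Viterbo. \emph{Invent. Math.} 90, 1987.

\bibitem[Hon04]{Hon} K.~Honda. Transversality theorems for harmonic forms. \emph{Rocky Mountain J. Math.} 34, 2004.

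\bibitem[Hut22]{Hut} M.~Hutchings. An elementary alternative to ECH capacities. \emph{Proc. Natl. Acad. Sci. USA} 119, 2022.

\bibitem[HT09]{HT} M.~Hutchings and C.~H.~Taubes. The Weinstein conjecture for stable Hamiltonian structures. \emph{Geom. Topol.} 13, 2009.

\bibitem[KR17]{KR} W.~Kazez and R.~Roberts. $C^0$ approximations of foliations. \emph{Geom. Topol.} 21, 2017.

\bibitem[KM04]{KM04} P.~Kronheimer and T.~Mrowka. Witten's conjecture and property P. \emph{Geom. Topol.} 8, 2004.

\bibitem[KM10]{KM10} P.~Kronheimer and T.~Mrowka. Knots, sutures, and excision. \emph{J. Differential Geom.} 84, 2010.

\bibitem[Kup94]{Kup} K.~Kuperberg. A smooth counterexample to the Seifert conjecture. \emph{Ann. of Math.} 140, 1994.

\bibitem[LM85]{LM} R.~Lockhart and R.~McOwen. Elliptic differential operators on noncompact manifolds. \emph{Ann. Scuola Norm. Sup. Pisa} 12, 1985.

\bibitem[MS12]{MSa} D.~McDuff and D.~Salamon. \emph{$J$-holomorphic curves and symplectic topology}. American Mathematical Society, second edition, 2012.

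\bibitem[MS21]{MSi} D.~McDuff and K.~Siegel. Symplectic capacities, unperturbed curves, and convex toric domains. arXiv:2111.00515.

\bibitem[Ni07]{Ni} Y.~Ni. Knot Floer homology detects fibred knots. \emph{Invent. Math.} 170, 2007.

\bibitem[OS00]{OS} P.~Ozsv\'ath and Z.~Szab\'o. Higher type adjunction inequalities in Seiberg-Witten theory. \emph{J. Differential Geom.} 55, 2000.

\bibitem[Pra24]{Pra} R.~Prasad. High-dimensional families of holomorphic curves and three-dimensional energy surfaces. arXiv:2405.01106.

\bibitem[PW18]{PW} P.~Przytycki and D.~Wise. Mixed 3-manifolds are virtually special. \emph{J. Amer. Math. Soc.} 31, 2018.

\bibitem[Sei26]{Seifert} A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four. Preprint, arXiv:2612.39742.

\bibitem[Str90]{Str} M.~Struwe. Existence of periodic solutions of Hamiltonian systems on almost every energy surface. \emph{Bol. Soc. Brasil. Mat.} 20, 1990.

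\bibitem[SZ16]{SZ} S.~Suhr and K.~Zehmisch. Linking and closed orbits. \emph{Abh. Math. Semin. Univ. Hambg.} 86, 2016.

\bibitem[Tau94]{T94} C.~H.~Taubes. The Seiberg-Witten invariants and symplectic forms. \emph{Math. Res. Lett.} 1, 1994.

\bibitem[Tau99]{T99} C.~H.~Taubes. Seiberg-Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic 2-forms. \emph{Geom. Topol.} 3, 1999.

\bibitem[Tau07]{T07} C.~H.~Taubes. The Seiberg-Witten equations and the Weinstein conjecture. \emph{Geom. Topol.} 11, 2007.

\bibitem[Thu86]{Thu} W.~Thurston. A norm for the homology of 3-manifolds. \emph{Mem. Amer. Math. Soc.} 59, no.~339, 1986.

\bibitem[Wen10]{Wen} C.~Wendl. Lectures on holomorphic curves in symplectic and contact geometry. arXiv:1011.1690.

\end{thebibliography}

\end{document}
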